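# Endoscopic character identities for all supercuspidal L-packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p$-adic fields of large residual characteristic, we prove that Kaletha's supercuspidal $L$-packets satisfy the endoscopic character identities for every element of the centralizer of the parameter. There is no regularity or depth assumption. This gives a canonical internal parametrization of the packets and completes the refined local Langlands conjecture for supercuspidal parameters over these fields. Solleveld's functoriality conjecture for all supercuspidal parameters follows.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with absolute Galois group $\Gamma$. Let $G$ be a quasi-split connected reductive $F$-group with a Whittaker datum $\mathfrak w$. Let $b\in G(\breve F)$ be basic, and let $G'=G_b$ be the corresponding inner form. Throughout, **$p$ exceeds a constant depending only on the rank of $G$ and the ramification index of $F/\mathbb Q_p$**. We do not compute this constant.

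Let $\varphi:W_F\to{}^LG$ be a supercuspidal (that is, discrete) parameter, with centralizer $S_\varphi$. Kaletha [K21] attaches to $\varphi$ a torus $S$ and a character of $S(F)$. Each admissible embedding $j:S\to G'$ gives a supercuspidal representation $\pi_j$, which may be reducible. The packet $\Pi_\varphi(G')$ consists of the irreducible constituents of the $\pi_j$. Put $S\Theta_\varphi=\sum_j\Theta_{\pi_j}$, with $j$ taken modulo $G'(F)$.

Each $s\in S_\varphi$ gives an elliptic endoscopic group $H_s$ and a supercuspidal parameter $\varphi_s$ for $H_s$. Put
$$\Theta_s=e(G')\,\mathrm{Tr}(S\Theta_{\varphi_s}),$$
where $e$ is the Kottwitz sign and $\mathrm{Tr}$ is endoscopic transfer, normalized by $\mathfrak w$ and $b$. For $z\in Z(\hat G)^\Gamma$ we have $\Theta_{zs}=\zeta_b(z)\Theta_s$, where $\zeta_b$ is the character attached to $b$.

**Theorem A.** *There is a unique bijection $\rho\mapsto\pi_{\varphi,\rho}$ from the set $\mathrm{Irr}(S_\varphi,\zeta_b)$ of irreducible representations on which $Z(\hat G)^\Gamma$ acts by $\zeta_b$ onto $\Pi_\varphi(G')$ such that*
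$$\Theta_s=\sum_\rho \operatorname{tr}\rho(s)\,\Theta_{\pi_{\varphi,\rho}}\qquad\text{for all }s\in S_\varphi .$$

By the comparison in [K18], this implies the corresponding statement for rigid inner twists, and so covers all connected reductive groups.

**Corollary B.** *Let $f:G\to\underline G$ have central kernel and abelian cokernel. Give $\underline G$ the Whittaker datum and basic element induced by $f$. Let $\underline\varphi$ be supercuspidal and $\varphi={}^Lf\circ\underline\varphi$. Then*
$$\pi_{\underline\varphi,\underline\rho}\circ f\cong\bigoplus_\rho \operatorname{Hom}_{S_{\underline\varphi}}(\underline\rho,\rho\circ\hat f)\otimes\pi_{\varphi,\rho}.$$

**Corollary C.** *For $b=1$, the representation $\pi_{\varphi,\rho}$ is $\mathfrak w$-generic if and only if $\rho$ is trivial.*

### Previous results

- Kaletha [K21] constructed a bijection $\mathrm{Irr}(S_\varphi,\zeta_b)\to\Pi_\varphi(G')$. It depends on a non-canonical normalization of intertwining operators.
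- Fintzen, Kaletha and Spice [FKS, Theorem 4.4.4] proved stability, and the identities for $s$ in the subgroup $\hat S^\Gamma\subset S_\varphi$, in characteristic zero and for large $p$. This subgroup is all of $S_\varphi$ for regular $\varphi$. In general their identities involve only the sums $\Theta_{\pi_j}$ and do not separate constituents. The remaining $s$ are left open in [K21], and [CF] (September 2026) still records only this partial result.
- Bourgeois and Mezo [BM] proved Corollary B, which is Solleveld's conjecture [So, Conjecture 2], when the groups are quasi-split and both parameters are regular. For general parameters of quasi-split groups they proved the inclusion of packets.
- In depth zero, Mishra [M] gives a pinned parametrization together with stability.

What is new here is the case $s\notin\hat S^\Gamma$, and with it the canonical parametrization and Corollary B in general.

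### Method

We compute $\Theta_s$ explicitly, following [K19, §6.3], and show that its Fourier coefficients in $s$ are orthonormal. It then suffices to prove that they have integral multiplicities.

A Kirillov-type computation, in the style of [AS] and [KM], reduces this to depth zero. Lusztig induction reduces it to one family of parameters for $\mathrm{GL}_n$ and $\mathrm{GU}_n$, in analogy with Bonnafé's treatment of finite groups with disconnected centre [B]. That case is settled by Brauer's induction theorem and a loop-rotation symmetry.

## 2. Standard functions

### 2.1 Conventions

Let $k=\mathbb F_q$ be the residue field, $\mathrm{Fr}$ an arithmetic Frobenius, and $P\subset I$ the wild inertia and inertia groups. Reciprocity sends uniformizers to arithmetic Frobenius elements.

Fix a character $\Lambda$ of $F$ that is trivial on $\mathfrak p$ but not on $\mathcal O$. Identify $\mathfrak g$ with $\mathfrak g^*$ by an invariant form for which $\mathfrak g_{x,r}$ and $\mathfrak g_{x,(-r)+}$ are dual. Adjoint orbits carry the Liouville measure, which is self-dual for $\Lambda\langle X,[\,\cdot,\cdot\,]\rangle$.

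We write $\mathsf G_x$ for the connected reductive quotient of $G'$ at $x$, and $\epsilon_{\mathsf G}=(-1)^{\operatorname{rank}_k\mathsf G}$. We write $T_G$ for a minimal Levi subgroup of the quasi-split inner form, and $\varepsilon(T-T')$ for the root number of $X^*(T)_{\mathbb C}-X^*(T')_{\mathbb C}$.

After a $z$-extension and a twist, we assume that $G_{\rm der}$ is simply connected and $\varphi$ is bounded. Write $\det:G\to D=G/G_{\rm der}$. Endoscopic $z$-pairs are chosen tame and are suppressed from the notation.

### 2.2 Embeddings

Let $T$ be an elliptic torus with a $\Gamma$-stable conjugacy class of embeddings as a maximal torus of $G$. Let $E(T)$ be the set of $F$-rational embeddings $T\to G'$ in this class. For regular $X\in\mathfrak t(F)$, put $a_\alpha=\langle X,H_\alpha\rangle$.

By [Ko], $\mathfrak w$ determines a Kostant section with the following property. The embedding $j_X:T\to G$ that takes $X$ into the section has trivial splitting invariant for the $a$-data $a_\alpha$. The formula for a change of $a$-data [LS87, §§2.3, 3.2] gives:

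**(2.1)** If $a_\alpha(X)/a_\alpha(X')$ is a norm from $F_\alpha$ for every symmetric root $\alpha$, then $j_X$ and $j_{X'}$ are $G_{\rm der}(F)$-conjugate.

We need to pair embeddings with elements $s\in\hat T$ that are $\Gamma$-fixed only modulo $Z(\hat G)$. Fix a large tame Galois extension $F_1/F$ and a uniformizer $\varpi_1$ of $\breve F_1$. For a cocharacter $\nu$, put $N(\nu)=N_{\breve F_1/\breve F}\,\nu(\varpi_1)$. Adjust $b$ in its class so that $\det b=N(\mu)$ with $\mu\in X_*(D)$.

For $j\in E(T)$, write $j=\mathrm{Ad}(g)j_X$ with $g\in G_{\rm der}(\breve F)$, and put $b_j=j_X^{-1}(g^{-1}b\,\mathrm{Fr}(g))$. Since $B(T_{\rm der})=X_*(T_{\rm der})_\Gamma$, there is a unique $\nu_j\in X_*(T)/I_\Gamma X_*(T_{\rm der})$ above $\mu$ with
$$b_j\in N(\nu_j)\,(1-\mathrm{Fr})T_{\rm der}(\breve F).$$
Here $I_\Gamma$ is the augmentation ideal. Set
$$\langle j,s\rangle=\nu_j(s)^{-1}.$$
For $s\in\hat T^\Gamma$ this is the usual pairing with $\mathrm{inv}(j_X,j)$. The opposite sign convention replaces $s$ by $s^{-1}$ and $\rho$ by $\rho^\vee$, so it does not affect Theorem A.

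The cocycle $z_s(w)=s\,w(s)^{-1}\in Z(\hat G)$ defines a character $\omega_s$ of $G'(F)$, and
$$\langle \mathrm{Ad}(g)j,s\rangle=\omega_s(g)\langle j,s\rangle\qquad(g\in G'(F)).\tag{2.2}$$
This is the adjointness of the connecting maps for $1\to T_{\rm der}\to T\to D\to1$; see [K13, Lemma 4.2]. The sign can be read off for unramified $T$: if $g\in G_{\rm der}(\breve F)\,j(t)$ and $t$ has valuation $\nu$, then $\nu_j$ changes by $(1-\mathrm{Fr})\nu$.

Changing $(b,\mu)$ within the class of $b$ multiplies $\langle j,s\rangle$ by a multiplicative function of $z_s$ alone. Indeed, suppose $\mu$ changes by $(\tau-1)\nu$, and lift $\nu$ to $\tilde\nu\in X_*(T)$. Then $N((\tau-1)\tilde\nu)$ is a Frobenius coboundary, functorially in $(T,\tilde\nu)$. So $\nu_j$ changes by $(\tau-1)\tilde\nu$ plus the image of a fixed element of $D(F)$ under the connecting map.

### 2.3 The functions

Suppose $\varphi$ normalizes a maximal torus $\hat T$ and maps $P$ into it. Tame $\chi$-data factor $\varphi$ through ${}^LT$ and give a character $\theta$ of $T(F)$. Choose a regular $X$ with $\theta(\exp Y)=\Lambda\langle X,Y\rangle$ on $\mathfrak t_{0+}$.

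An element of $G'(F)$ that is compact modulo the centre has a topological Jordan decomposition $\gamma_0\exp Y$ modulo the split centre. Let $J$ be the connected centralizer of $\gamma_0$. Let $E(T)^{\gamma_0}$ be the set of $j$ with $\gamma_0\in jT(F)$. Through $j\mapsto jX$ it is a finite union of adjoint orbits of $J(F)$, so it carries a measure. For such $j$, define
$$\eta(j,\gamma_0)=e(G')e(J)\,\varepsilon(T_G-T_J)\prod_\alpha\chi_\alpha\Big(\frac{\alpha(\gamma_0)-1}{a_\alpha}\Big)=\prod_\alpha f_\alpha\lambda_\alpha^{-1}\chi_\alpha\Big(\frac{\alpha(\gamma_0)-1}{a_\alpha}\Big).\tag{2.3}$$
The products run over $\Gamma$-orbits of roots with $\alpha(\gamma_0)\ne1$. For symmetric $\alpha$, $f_\alpha$ is the toral invariant and $\lambda_\alpha$ is the Langlands constant of $F_\alpha/F_{\pm\alpha}$. Both are $1$ for asymmetric $\alpha$. The second equality follows from the formula $e(G')\varepsilon(T-T_G)=\prod f_\alpha\lambda_\alpha$ of [K15, §4], applied to $G'$ and to $J$.

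Define
$$\Theta[T,X,s](\gamma_0\exp Y)=\int_{E(T)^{\gamma_0}}\langle j,s\rangle\,\eta(j,\gamma_0)\,\theta(j^{-1}\gamma_0)\,\Lambda\langle jX,Y\rangle\,dj,\tag{2.4}$$
and extend by zero to the other elements. The integral is a finite sum of Fourier transforms of orbital integrals. The product $\eta\theta$ does not depend on the $\chi$-data. The formula is compatible with products, and with pull-back along homomorphisms that induce an isomorphism of adjoint groups.

### 2.4 What we use about the packets

Put $\hat M=\mathrm{Cent}(\varphi(P))$ and $\hat C=\mathrm{Cent}(\varphi(I))^\circ$. Then $\hat M$ is a Levi subgroup, $\hat C$ is a torus, and $\hat S=\mathrm{Cent}(\hat C,\hat M)$ is a maximal torus [K21, §4.1]. Put $\bar S_\varphi=S_\varphi/Z(\hat G)^\Gamma$. We use two facts.

- **(P1)** $S\Theta_\varphi=\Theta[S,X,1]$ whenever $a_\alpha$ is a unit for all roots of $M$. This is the character formula of [FKS, §4.3], summed over $j$.
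- **(P2)** For the elliptic inner product, $\langle S\Theta_\varphi,S\Theta_{\varphi'}\rangle$ is $|\bar S_\varphi|$ if $\varphi'\sim\varphi$, and is $0$ otherwise.

Fact (P2) follows from [K21, Corollary 3.4.7, Propositions 4.1.8 and 4.3.2]. These show that distinct packets are disjoint, and that $\dim\operatorname{Hom}(\pi_j,\pi_{j'})$ is the number of $w\in S_\varphi/\hat S^\Gamma$ with $j'$ conjugate to $jw$.

Let $\mathcal S\supset S_\varphi$ be the group of $s\in\hat G$ that commute with $\varphi$ modulo $Z(\hat G)$. For $s\in\mathcal S$, put $\hat H_s=\mathrm{Cent}(s)^\circ$ and $\mathcal H_s=\hat H_s\varphi(W_F)$. The torus attached to $\varphi_s$ is $T_s$, where
$$\hat T_s=\mathrm{Cent}\big((\hat C^s)^\circ,\ \hat H_s\cap\hat M\big).$$
Call $X\in\mathfrak t_s(F)$ *admissible* if it is as in §2.3 and satisfies the condition of (P1) for $H_s$. When taking inner products we choose $s$ in a compact subgroup; this only changes $s$ by a central element.

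## 3. Transfer and orthogonality

Let $H=H_s$, and let $U$ be a torus with admissible embeddings $i:U\to H$ and $j:U\to G'$. The transfer factor, without its discriminant term, is
$$\Delta(iu,ju)=\varepsilon(T_G-T_H)\,\langle j,s\rangle\,\Delta_{II}[a,\chi](u)\,\Delta_{III_2}[\chi](u).\tag{3.1}$$
Here $a$ and $\langle j,s\rangle$ are defined using any regular element of $\mathfrak u(F)$.

We use (3.1) to define $\mathrm{Tr}$ and $\Theta_s$ for all $s\in\mathcal S$. Statements about a single $s$ reduce to ordinary endoscopy by the following device.

**Untwisting.** Consider functions with $\Theta(g\gamma g^{-1})=\omega_s(g)\Theta(\gamma)$, at a strongly regular $\gamma$ with centralizer $U$. They vanish at $\gamma$ unless $\omega_s$ is trivial on $U(F)$. In that case $\gamma$ and $b$ lift to $G_1=G\times_DU$. The image of $s$ in $\hat G_1$ centralizes the parameter, after multiplication by a central element.

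**Proposition 3.1.** *For $(T,X)$ as in §2.3 and $s\in\mathcal S\cap\hat T$,*
$$e(G')\,\mathrm{Tr}\,\Theta^{H}[T,X,1]=\Theta[T,X,s].$$
*In particular, $\Theta_s=\Theta[T_s,X,s]$ for every admissible $X$.*

*Proof.* By untwisting we may take $s\in S_\varphi$. Evaluate the transfer at $\gamma_0\exp Y$. It is a sum over stable classes $\gamma_H$ and stable classes of embeddings $i:T\to H$ whose image contains $\gamma_{H,0}$.

Put $t=i^{-1}\gamma_{H,0}$. The sum can then be indexed by stable classes of embeddings $j:T\to J$, with $t=j^{-1}\gamma_0$, and by stable classes $Y_H\in\mathfrak j_H$ matching $Y$. Here $J_H$ is the quasi-split form of the connected centralizer of $t$ in $H$. It is an endoscopic group of $J$.

All characters in (3.1) are tame. Hence $\Delta(t\exp Y_H,\gamma_0\exp Y)$ is unchanged when $(Y_H,Y)$ is multiplied by $p^2$. By descent [LS90], it is a Lie algebra transfer factor $\Delta_t(Y_H,Y)$.

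Waldspurger's theorem [W97], unconditional by [N], states that
$$\sum_{Y_H}\Delta_t(Y_H,Y)\,|D(Y_H)|^{1/2}\,\widehat{S\mu}_X(Y_H)=\frac{\gamma(\mathfrak j)}{\gamma(\mathfrak j_H)}\sum_{X'}\Delta_t(X,X')\,|D(Y)|^{1/2}\,\hat\mu_{X'}(Y).$$
Here $\mu$ and $S\mu$ are orbital and stable orbital integrals, and $\gamma(\cdot)$ is the Weil constant. The case of inner forms shows that $\Theta^H[T,X,1]$ is stable. By [K15, §4],
$$\gamma(\mathfrak j)/\gamma(\mathfrak j_H)=e(J)\,\varepsilon(T_{J_H}-T_J)\prod\chi_\alpha(\langle H_\alpha,H_\alpha\rangle/2),$$
with the product over symmetric orbits of roots of $J$ outside $J_H$.

Compute $\Delta_t(X,jX)$ from (3.1) with $U=T$. The roots of $J$ contribute $\chi_\alpha(d\alpha(X)/a_\alpha)$, which cancels the last product. The other roots complete the product in (2.3) from $H$ to $G$. The character $\Delta_{III_2}$ converts the character $\theta$ for $H$ into the one for $G$. The three root numbers multiply to $\varepsilon(T_G-T_J)$. This gives (2.4), and the last assertion follows from (P1). ∎

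From (2.2) and (2.4), for $r,s\in\mathcal S$,
$$\Theta_s(g\gamma g^{-1})=\omega_s(g)\Theta_s(\gamma),\qquad \Theta_{rsr^{-1}}=\omega_r^{-1}\Theta_s.\tag{3.2}$$

The next proposition is the stabilization of the elliptic inner product; compare [A, §3].

**Proposition 3.2.** *Let $s,s'\in\mathcal S$ with $\omega_s=\omega_{s'}$. There are constants $c_g$ such that, for stable functions $\mathcal A,\mathcal A'$ on $H_s,H_{s'}$,*
$$\langle\mathrm{Tr}\mathcal A,\mathrm{Tr}\mathcal A'\rangle=\sum_gc_g\langle\mathcal A,g^*\mathcal A'\rangle .$$
*The sum is over $g\in\hat G/\hat H_s$ with $gsg^{-1}\in s'Z(\hat G)$ and $g\mathcal H_sg^{-1}=\mathcal H_{s'}$. If $s,s'\in S_\varphi$ and $gsg^{-1}=zs'$, then $c_g=\zeta_b(z)\,|Z(\hat H_s)^\Gamma/Z(\hat G)^\Gamma|$.*

*Proof.* Write the inner product as a sum over stable classes of elliptic tori $U$ and over $j\in E(U)/G'(F)$. Expand both transfers by (3.1). This gives a sum over pairs of embeddings of $U$ into $H_s$ and $H_{s'}$.

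The sum over $j$ kills a pair unless the two elements of $\hat U$ defined by $s$ and $s'$ agree modulo $Z(\hat G)$. For a fixed first embedding, the surviving second embeddings correspond to the cosets $g$. The number of $j$ is $|\hat U^\Gamma/Z(\hat G)^\Gamma|$, and the corresponding number for $H_s$ is $|\hat U^\Gamma/Z(\hat H_s)^\Gamma|$. Their ratio gives the constant. ∎

**Proposition 3.3.** *Theorem A holds if, for each $\pi\in\Pi_\varphi(G')$, the function $s\mapsto\langle\Theta_s,\Theta_\pi\rangle$ is the character of a representation of $S_\varphi$.*

*Proof.* By Proposition 3.2 and (P2), $\langle\Theta_s,\Theta_{s'}\rangle$ is the sum of $\zeta_b(z)$ over the $g\in\bar S_\varphi$ with $gsg^{-1}=zs'$ and $z$ central. This is the second orthogonality relation for $\mathrm{Irr}(S_\varphi,\zeta_b)$. Hence the functions
$$\Theta_\rho=|\bar S_\varphi|^{-1}\sum_{s\in\bar S_\varphi}\operatorname{tr}\rho(s^{-1})\,\Theta_s$$
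are orthonormal, and $\Theta_s=\sum_\rho\operatorname{tr}\rho(s)\Theta_\rho$.

By hypothesis, the numbers $\langle\Theta_\rho,\Theta_\pi\rangle$ are nonnegative integers. The equality $\sum_\rho\dim\rho\cdot\Theta_\rho=S\Theta_\varphi$ shows that this matrix has no zero row or column. Both families are orthonormal, so by Cauchy–Schwarz they coincide on the elliptic set, up to a bijection.

By [A, Theorem 6.2], each $\Theta_s$ is a combination of elliptic tempered characters. Such combinations are determined by their values on the elliptic set. So the identities hold everywhere. Uniqueness follows by Fourier inversion. ∎

## 4. Reduction to depth zero

### 4.1 Twisted Levi subgroups

Let $\hat L\supset\hat S$ be a Levi subgroup normalized by $\varphi$, and let $L$ be the associated quasi-split group. By [Kdc, §6], $\chi$-data for the weights of $Z(L)^\circ$ on $\mathfrak g$ give an embedding ${}^LL\to{}^LG$. For a maximal torus $T$ of $L$, the composite ${}^LT\to{}^LL\to{}^LG$ is the Langlands–Shelstad embedding for the inflated $\chi$-data.

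Thus $\varphi$ comes from a parameter $\varphi_L$, and both give the same character $\theta$ whenever $\hat T\subset\hat L$. The next lemma matches the base points.

**Lemma 4.1.** *Let $Z\in\mathrm{Lie}\,Z(L)(F)$ satisfy $\langle Z,H_\alpha\rangle\neq0$ for all roots outside $L$. There are an embedding $L\to G$ and a Kostant section for $L$ with the following property. If $Z+X\in\mathfrak t(F)$ is regular, and $\langle Z+X,H_\alpha\rangle/\langle Z,H_\alpha\rangle$ is a norm from $F_\alpha$ for all symmetric $\alpha$ outside $L$, then $j^G_{Z+X}$ and $j^L_X$ are $G_{\rm der}(F)$-conjugate.*

*Proof.* The point of the Kostant section of $G$ with the invariants of $Z$ has Jordan decomposition $Z+N$. This defines the embedding of $L$. The element $N$ is regular nilpotent in $\mathfrak l$, and we take a Kostant section of $L$ through $N$.

By (2.1) we may replace $X$ by $p^{2a}X$ with $a$ large. Then $Z+j_X^L(X)$ is close to $Z+N$. The $G_{\rm der}(F)$-conjugates of the Kostant section form an open set, so they contain this element. ∎

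Let $j\in E(S)$, and let $L'\subset G'$ be the centralizer of $jZ$. We equip $L'$ with the basic element $N(\nu_j)$ and with the image of $\nu_j$ in $X_*(L/L_{\rm der})$. In the situation of the lemma, the pairings $\langle\,\cdot\,,s\rangle$ for $L$ and for $G$ then agree on all embeddings into $L'$.

### 4.2 The depth-zero statement

Suppose $\varphi$ is tame. Let $x$ be a point of the reduced building of $G'$, and put $K=G'(F)_x$. Let $\mathcal F_x(s,\gamma)$ be the average of $\Theta_s$ over $\gamma\,G'(F)_{x,0+}$.

This equals the average over $\gamma\,J(F)_{x,0+}$, because $\mathrm{Ad}(\gamma)-1$ is invertible modulo $\mathfrak p$ on $\mathfrak g/\mathfrak j$. So $\mathcal F_x$ is given by (2.4), with the integral restricted to $jX\in\mathfrak g_{x,0}$.

A *twisted representation* is a finite-dimensional space with representations $\tau$ of $K/G'(F)_{x,0+}$ and $A$ of $\mathcal S$ such that
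$$A_s\tau(g)=\omega_s(g)\tau(g)A_s.$$
It is a representation of a central extension $\mathcal G$ of $\mathcal S\times K/G'(F)_{x,0+}$. Its character is $\operatorname{tr}(\tau(\gamma)A_s)$. By (3.2), $\mathcal F_x$ is a class function on $\mathcal G$. The group $\mathcal G$ is finite modulo a central subgroup under which $\mathcal F_x$ transforms by a character, so ordinary character theory applies.

**Theorem D.** *For tame $\varphi$, the function $\mathcal F_x$ is the character of a twisted representation, possibly zero.*

### 4.3 Theorem D implies Theorem A

Let $\varphi$ be arbitrary and $\pi\in\Pi_\varphi(G')$. The construction of $\pi$ gives twisted Levi subgroups $M'=G^0\subset G^1\subset\dots\subset G'$, characters $\phi_i$ of $G^i(F)$ of depth $r_i$, and a vertex $x$ for $M'$.

Put $\phi=\prod\phi_i|_{M'(F)}$. Put $Z=\sum Z_i$, where $Z_i\in\mathrm{Lie}\,Z(G^i)$ represents $\phi_i$. Let
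$$K_1=M'(F)_{x,0+}\prod_iG^{i+1}(F)_{x,r_i/2},$$
define $K_2$ in the same way with $r_i/2+$, and let $V=K_1/K_2$.

Then $\pi$ is compactly induced from a representation $\tau\otimes\kappa$ of $M'(F)_xK_1$. Here $\tau$ is irreducible and trivial on $K_1$, and $\kappa$ is the twisted Weil–Heisenberg representation of [FKS].

Outside $M$ we use the $\chi$-data $\chi''$ of [FKS, §4.2], which are inflated from $Z(M)^\circ$. Then $\varphi_M$ is the twist by $\phi$ of a tame parameter $\varphi^0$, and $S_{\varphi^0}=S_\varphi$. If $X^0$ is admissible for $(\varphi^0,s)$, then $X=Z+X^0$ is admissible for $(\varphi,s)$, and Lemma 4.1 applies.

Let $\eta^{G/M}(\gamma_0)$ be the part of (2.3) coming from roots outside $M$. By the first expression in (2.3) and the inflation property, it does not depend on the maximal torus of $M'$ containing $\gamma_0$.

**Lemma 4.2.** *Let $\gamma_0\exp Y_0\in M'(F)_x$ and $Y\in Y_0+\log K_1^{\gamma_0}$. Then*
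$$\operatorname{tr}\kappa(\gamma_0\exp Y)=|V^{\gamma_0}|^{1/2}\,\phi(\gamma_0)\,\eta^{G/M}(\gamma_0)\ \operatorname*{avg}_{h\in K_1^{\gamma_0}}\Lambda\langle\mathrm{Ad}(h)Z,Y\rangle .$$

*Proof.* First let $Y=0$. Choose a maximal torus of $M'$ containing $\gamma_0$ whose building contains $x$. By Gérardin's formula ([G]; [AS, Proposition 3.8]), the untwisted Weil representation has trace
$$|V^{\gamma_0}|^{1/2}(-1)^c\,\epsilon_{\sharp,x}(\gamma_0).$$
Here $c$ counts the symmetric orbits of roots in $V$ with $\alpha(\gamma_0)\ne1$.

With the minimally ramified data $\chi'$ of [K19, §4.7], the factor of $\alpha$ in (2.3) is $-1$ for these orbits, $f_\alpha$ for ramified symmetric $\alpha$, and $1$ otherwise. The product is $(-1)^c\epsilon_f(\gamma_0)$. Passing from $\chi'$ to $\chi''$ multiplies it by $\epsilon_\flat(\gamma_0)$ [FKS, §4.2]. The twisting character restricts to $\epsilon_{\sharp,x}\epsilon_\flat\epsilon_f$ on every such torus [FKS, Theorem 3.4]. This proves the case $Y=0$.

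In general, put $u=\exp Y_0$, and factor $\kappa$ according to $V=V^{\gamma_0}\oplus V'$. On $V'$ the element $\gamma_0u$ has no eigenvalue $1$. Its Weil character there depends only on $\det(\gamma_0u-1)$, so it equals that of $\gamma_0$.

On $\langle u\rangle K_1^{\gamma_0}$, the first factor is induced from the character $\Lambda\langle Z,\log(\cdot)\rangle$ of the subgroup given by a $u$-stable Lagrangian. The formula for an induced character gives the stated average. ∎

Now average $\Theta_s\cdot\overline{\operatorname{tr}\kappa}$ over $\gamma K_1$, where $\gamma=\gamma_0\exp Y_0$. As in §4.2, we may average over $\gamma_0\exp(Y_0+\log K_1^{\gamma_0})$. By invariance we may drop $h$ in Lemma 4.2. The average then restricts (2.4) to the $j$ with
$$jX\in Z+(\log K_1^{\gamma_0})^\perp=\mathrm{Ad}(K_2^{\gamma_0})\big(Z+\mathfrak m^{\gamma_0}_{x,0}\big).$$
This equality follows by successive approximation, since $\operatorname{ad}Z$ is invertible on $\mathfrak g^{i+1}/\mathfrak g^i$ and shifts depth by $-r_i$. Conjugation by $K_2^{\gamma_0}$ changes the $\mathfrak m$-component only by $\mathfrak m_{x,0+}$, so it does not change the integrand.

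Suppose $jX\in Z+\mathfrak m_{x,0}$. Then $jT_s\subset M'$, and $jZ$ is a Weyl conjugate of $Z$ that differs from $Z$ by an integral element. Genericity of the $Z_i$ gives $jZ=Z$. So $j$ is an admissible embedding into $M'$, with $jX^0\in\mathfrak m_{x,0}$.

Modulo $\mathfrak m$, the lattices $\log K_1^{\gamma_0}$ and $\log K_2^{\gamma_0}$ are dual for the Liouville form. The directions transverse to $\mathfrak m$ therefore contribute the volume $|V^{\gamma_0}|^{-1/2}$. All constants in Lemma 4.2 cancel, and the average equals $\mathcal F_x^{M'}(s,\gamma)$, formed with $\varphi^0$.

Let $\mathcal V$ be the twisted representation given by Theorem D. The inducing character is a sum of matrix coefficients of $\pi$, so
$$\langle\Theta_s,\Theta_\pi\rangle=\operatorname*{avg}_{\gamma}\ \mathcal F_x^{M'}(s,\gamma)\,\overline{\operatorname{tr}\tau(\gamma)}=\operatorname{tr}\big(A_s\mid\operatorname{Hom}(\tau,\mathcal V)\big).$$
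Proposition 3.3 now gives Theorem A.

## 5. Reduction of Theorem D to type A

From now on $\varphi$ is tame. We use induction on $\dim G_{\rm der}$; the case of tori is immediate. Put $\mathcal S^0=\mathcal S\cap\hat S$ and $\Omega=\mathcal S/\mathcal S^0$.

**Lemma 5.1.** *Let $\Omega_1\subset\Omega$ be a subgroup with preimage $\mathcal S_1$, and put $\hat L=\mathrm{Cent}((\hat C^{\Omega_1})^\circ)$. If Theorem D holds for $L$, then the restriction of $\mathcal F_x$ to $\mathcal S_1\times K$ is the character of a twisted representation.*

*Proof.* We have $\hat T_s\subset\hat L$ for $s\in\mathcal S_1$. The group $L$ is the centralizer of an unramified torus, so we can use unramified $\chi$-data outside $L$.

Take admissible elements $X_s$ for $L$. Since $q$ is large, there is an integral $Z\in\mathrm{Lie}\,Z(L)$ such that all $\langle Z,H_\alpha\rangle$ and $\langle Z+X_s,H_\alpha\rangle$, for $\alpha$ outside $L$, are units. We use $X=Z+X_s$ for $G$. Lemma 4.1 applies.

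*Orbits.* If $jX\in\mathfrak g_{x,0}$, then $x$ lies in the building of the centralizer $L'$ of $jZ$ [KM, §2]. Group the $j$ according to the $K$-orbit of $jZ$. Fix $\gamma_0\in L'(F)_x$, and put $J_L=J\cap L'$. Let $\mathsf J\supset\mathsf J_L$ be the reductive quotients at $x$. We intersect all groups with $G_{\rm der}$ here, so that our functions are invariant.

The Liouville measure for $J_L$, with its weights, pushes forward to a function $\beta$ on $\mathrm{Lie}\,\mathsf J_L(k)$. Since $\operatorname{ad}(jX)$ is invertible modulo $\mathfrak p$ on $\mathfrak j/\mathfrak j_L$, the corresponding function for $J$ is
$$q^{-(\dim\mathsf J-\dim\mathsf J_L)/2}\sum_{g\in\mathsf J(k)/\mathsf J_L(k)}{}^g\beta=q^{-(\dim\mathsf J-\dim\mathsf J_L)/2}R^{\mathsf J}_{\mathsf J_L}\beta .$$

*Fourier transform.* For large $p$, the unitary Fourier transform commutes with Lusztig induction up to the sign $\epsilon_{\mathsf J}\epsilon_{\mathsf J_L}$. This is Letellier's theorem [L], completed in [LHT]. Translation by $Z$ does not affect a Fourier transform at nilpotent elements.

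*Signs.* Compute with a maximally unramified torus of $L'$ whose building contains $x$. A symmetric root outside $L$ is unramified, so $\lambda_\alpha=-1$. It has $f_\alpha=1$ exactly when it gives a root of $\mathsf G_x$ [K19, §4.5]. Counting symmetric Frobenius orbits gives
$$e(G')e(L')\,\varepsilon(T_G-T_L)=\epsilon_{\mathsf G_x}\epsilon_{\mathsf L_x}.$$
The same holds for $J_L\subset J$. The $\chi_\alpha$ outside $L$ are evaluated at units. Hence $\eta^G/\eta^L=\epsilon_{\mathsf G_x}\epsilon_{\mathsf L_x}\epsilon_{\mathsf J}\epsilon_{\mathsf J_L}$.

So the $K$-orbit of $jZ$ contributes to $\mathcal F_x(s,\gamma_0u)$ the amount
$$\epsilon_{\mathsf G_x}\epsilon_{\mathsf L_x}\sum_g R^{\mathsf J}_{\mathsf J\cap{}^g\mathsf L_x}\big({}^g\mathcal F_x^{L'}(s,\gamma_0\,\cdot)\big)(u).$$
Here $g$ runs over the double cosets of $\mathsf J(k)$ and $L'(F)_x$ in $K/G'(F)_{x,0+}$ for which $g^{-1}\gamma_0g$ lies in the image of $L'(F)_x$.

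This is the character formula for Lusztig induction in a disconnected group [DM, §2]. We apply it to $\mathcal G$, which acts algebraically on the reductive quotient of $G'_{\rm der}$. The subgroup coming from $\mathcal S_1\times L'(F)_x$ normalizes each parabolic with Levi $\mathsf L_x$, because it centralizes the torus defining $\mathsf L_x$. Thus
$$\mathcal F_x|_{\mathcal S_1\times K}=\sum_{jZ\bmod K}\epsilon_{\mathsf G_x}\epsilon_{\mathsf L_x}\,R_{\mathsf L_x}^{\mathsf G_x}\mathcal F_x^{L'}.\tag{5.1}$$

Finally, (5.1) for $S\subset L$ shows that $\mathcal F^{L'}_x(1,\cdot)$ restricts on $\mathsf L_x(k)$ to a sum of Deligne–Lusztig representations. Their torus characters are non-singular for $\mathsf G_x$ [K21, §3.1]. For such characters the cohomology is concentrated in the middle degree [DL, Corollary 9.9]. By transitivity of induction, each term of (5.1) is a true character. ∎

**Reduction to simple factors.** Write $G_{\rm ad}=\prod\mathrm{Res}_{E_i/F}G_{i,\rm ad}$ with absolutely simple factors. Choose any tame $z$-extensions $G_i$, and put $G^*=\prod\mathrm{Res}_{E_i/F}G_i$. We claim that it suffices to treat the $G_i$.

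By §2.2 we may concentrate $(b,\mu)$ in one factor of each Weil restriction. All terms of (2.3) and (2.4) are then compatible with Shapiro's lemma, with $\Lambda\circ\mathrm{tr}$ as the additive character. This gives Theorem D for $G^*$.

The group $G_2=G\times_{G_{\rm ad}}G^*$ is a $z$-extension of $G$, and it embeds in $G^*\times G_2/G_{2,\rm der}$ with the same derived group. The pair $(b,\mu)$ lifts to $G_2$. The parameter of $G_2$ lifts to a tame parameter of the larger group, by extending $\theta$. Theorem D follows for $G_2$ by restriction. It descends to $G$, since $G_2'(F)_x\to G'(F)_x$ is onto.

**The remaining case.** Let $G_{\rm ad}$ be absolutely simple. If $(\hat C^\Omega)^\circ$ is not central, Lemma 5.1 and induction finish the proof. So suppose it is central.

Let $\sigma$ generate tame inertia, and put $\hat\sigma=\varphi(\sigma)$. The group $\Omega$ lies in the component group of $\hat G_{\rm ad}^{\hat\sigma}$. That group embeds in the coinvariants $Z(\hat G_{\rm sc})_\sigma$, and acts on $\hat C_{\rm ad}$ through symmetries of an alcove [R].

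Since $\Omega$ has no fixed vector, it is transitive on the vertices of the alcove. Hence $|\Omega|\geq1+\dim\hat C_{\rm ad}$. If $\sigma$ acts by an outer automorphism, then $|Z(\hat G_{\rm sc})_\sigma|\le2$, and $\dim\hat C_{\rm ad}=1$ only in type $A_2$, where the coinvariants are trivial. So $\sigma$ acts trivially. The inequality then forces type $A_{n-1}$ and $\Omega\cong\mathbb Z/n$.

We may therefore take $G=\mathrm{GL}_n$ or the unramified $\mathrm{GU}_n$.

## 6. The groups $\mathrm{GL}_n$ and $\mathrm{GU}_n$

Now the eigenvalues of $\hat\sigma$ form a coset of $\mu_n$, and $\Omega$ is generated by an $n$-cycle. The torus $S$ is unramified, $S(F)=Z(G)(F)S(F)_0$, and $S_\varphi=\hat S^\Gamma$. Let $\Phi$ be the action of Frobenius on $X_*(S)$. After an unramified twist, the central character is trivial on a uniformizer.

Call $s\in\mathcal S$ *primitive* if its image generates $\Omega$. If $s$ has image $w$, then
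$$\theta\circ w=\theta\,\omega_s^{-1}\quad\text{on }S(F).\tag{6.1}$$

### 6.1 The multiplicity function

Put $K^0=Z(G)(F)G'(F)_{x,0}$. For $j\in E(S)$ with vertex $x$, let $\tau_j^0$ be the Deligne–Lusztig representation of $K^0$. Since $\hat\sigma$ has trivial stabilizer in the Weyl group, both $\tau_j^0$ and $\tau_j=\operatorname{Ind}_{K^0}^K\tau_j^0$ are irreducible.

By (5.1) with $L=S$, the restriction of $\mathcal F_x$ to $\mathcal S^0\times K$ is the character of $\bigoplus_{j\bmod K}\tau_j$. An element $t\in\mathcal S^0$ acts on the summand $\tau_{j'}^0$ by $\langle j',t\rangle$.

Decompose $\mathcal F_x=\sum_\tau\mathcal F^\tau$, where $\mathcal F^\tau(s,\cdot)$ is a sum of matrix coefficients of the irreducible representation $\tau$ of $K$. Only $\tau$ with central character $\theta$ occur. By (3.2), $\mathcal F^\tau$ is supported on $\mathcal S_\tau\times K$, where $\mathcal S_\tau=\{s:\tau\otimes\omega_s\cong\tau\}$.

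By Clifford theory, it suffices to show that each $\mathcal F^\tau$ is a character on $\mathcal S_\tau\times K$. If $\mathcal S_\tau$ does not map onto $\Omega$, this follows from Lemma 5.1 and induction.

**Lemma 6.1.** *At most one $\tau$ has $\mathcal S_\tau$ mapping onto $\Omega$. If it exists, then $\tau=\tau_j$ for some $j$, and $\mathcal S_\tau=\mathcal S$. Moreover, $\mathsf G_x$ has $d$ blocks $\mathrm{GL}_{n/d}$ over $\bar k$, for some $d\mid n$. For each generator $w$ of $\Omega$, some $\gamma\in K$ normalizes $jS$ and induces $w$. This element permutes the blocks cyclically and generates $K/K^0\cong\mathbb Z/d$.*

*Proof.* A constituent of $\tau$ on $\mathsf G_x(k)$ occurs in the Deligne–Lusztig character of some pair $(S',\theta')$, where $S'$ is an unramified torus whose building contains $x$. The pair defines $\hat\sigma'\in\hat G$, whose conjugacy class depends only on $\tau$.

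By hypothesis, this class is invariant under multiplication by $\mu_n\subset\mathrm{SL}_n$. By the central character, $\hat\sigma'\equiv\hat\sigma$ modulo $\mathrm{SL}_n$. Hence we may take $\hat\sigma'=\hat\sigma$. Both Frobenius actions send $\hat\sigma$ to $\hat\sigma^q$, so they agree. Thus $(S',\theta')$ comes from some $j\in E(S)$, and $\tau=\tau_j$.

The characters $\omega_t$, for $t\in\mathcal S^0$, are trivial on $K^0$, so $\mathcal S_\tau=\mathcal S$. By (6.1), the pairs $(S,\theta)$ and $(S,\theta\circ w)$ are $K$-conjugate. This gives $\gamma$.

Choose coordinates in which $j=j_X$ and $b=N(\nu)\in S(\breve F)$. Take the hyperspecial vertex of $j_XS$ as origin. Let $\xi w$ be the image of $\gamma$ in the extended affine Weyl group. Then
$$(\Phi-1)x=\nu_{\rm ad},\qquad(w-1)x=\xi_{\rm ad},\qquad(w-1)\nu=(\Phi-1)\xi.\tag{6.2}$$
The second equation gives $x\equiv l\rho^\vee/n$ modulo $X_*(S_{\rm ad})$ for some $l\in\mathbb Z/n$. The statements on blocks follow, with $d$ the order of $l$.

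Since $\Phi$ commutes with $w$, it acts on $X_*(S_{\rm ad})$ as $\pm w^a$. For the sign $+$, ellipticity makes $a$ a unit modulo $n$, and the class of $\nu_{\rm ad}$ in $\mathbb Z/n$ is $\pm al$. So $b$ determines $l$. For the sign $-$, the first equation gives $2l=0$, so $d$ determines $l$.

In both cases $\nu_{\rm ad}$ is determined modulo $(\Phi-1)X_*(S_{\rm ad})$. Hence $j$ is determined up to $G'_{\rm ad}(F)$, and therefore up to $K$. ∎

Fix this $\tau$ and $j$. Since $\Omega$ is cyclic, (3.2) shows that the action of $\mathcal S^0$ on $\tau$ extends to a twisted representation $(\tau,A)$. By Schur's lemma,
$$\mathcal F^\tau(s,g)=m(s)\operatorname{tr}(\tau(g)A_s)$$
for a class function $m$ on $\mathcal S/Z(\hat G)$ that equals $1$ on $\mathcal S^0$. **It remains to show that $m$ is a linear character.**

If $s$ is not primitive, then $m$ is a linear character on $\langle s,\mathcal S^0\rangle$, by Lemma 5.1. If $s$ is primitive, then $\mathcal F_x(s,\cdot)=\mathcal F^\tau(s,\cdot)$, by Lemma 6.1.

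### 6.2 The totally ramified torus

Let $s_1$ be primitive and $T=T_{s_1}=H_{s_1}$. Put $\mathcal S_T=\mathcal S\cap\hat T=\langle s_1\rangle Z(\hat G)$. Over $\breve F$, the torus $T$ comes from the totally ramified extension of degree $n$. Take $X$ of valuation $1/n$.

For $j\in E(T)$, the lattices stable under $jX$ form a single chain, that is, an alcove. Let $y$ be its barycentre. Then $jX\in\mathfrak g_{y,1/n}$ has nonzero coefficients on all $n$ affine simple roots, and their product is prescribed by $X$. For a given alcove, these coefficients classify $j$ up to $G'(F)_{y,0+}$.

We have $jX\in\mathfrak g_{x,0}$ exactly when $x$ lies in the closure of the alcove. In that case the reduction of $jX$ is regular nilpotent.

Let $\mathcal O$ be the finite set of $G'(F)_{x,0+}$-orbits of such $j$. Put $W_j=\mathfrak g_{y,0}/(\mathfrak g_{x,0+}+j\mathfrak t_0)$. The lattice $\mathfrak g_{y,0}/j\mathfrak t_0$ is self-dual for the Liouville form. So for $s\in\mathcal S_T$, the average of $\Theta[T,X,s]$ over cosets of $G'(F)_{x,0+}$ is
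$$\mathcal F^T(s,\gamma_0\exp Y)=\sum_{j\in\mathcal O^{\gamma_0}}\langle j,s\rangle\,\eta(j,\gamma_0)\,\theta(j^{-1}\gamma_0)\,|W_j^{\gamma_0}|^{-1}\Lambda\langle jX,Y\rangle.\tag{6.3}$$
For primitive $s$ this is $\mathcal F_x(s,\cdot)$.

**Lemma 6.2.** *For primitive $s$, the number $d\cdot m(s)$ is a sum of at most $d$ roots of unity.*

*Proof.* Take $s$ of finite order. Choose a Borel pair of $\mathsf G_x$, with unipotent radical $\mathsf U$ and Borel subalgebra $\mathsf b$. Let $N$ be a regular nilpotent element in the sum of the negative simple root spaces, and put $\psi=\Lambda\langle N,\log(\cdot)\rangle$ on $\mathsf U(k)$.

The $\psi$-eigenspace of $\tau$ consists of one line in each of the $d$ summands. Choose a semisimple $\gamma'\in K^0\gamma$ fixing the Borel pair and $N$, where $\gamma$ induces the image of $s$. By (6.1), $\tau(\gamma')A_s$ preserves each line. Its successive eigenvalues differ by $\omega_s(\gamma')$, which is therefore a $d$-th root of unity.

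The character $\omega_s$ has order $d$ on the centre of $\mathsf G_x(k)$, so we can arrange that $\omega_s(\gamma')=1$. Then the average of $\psi(u)^{-1}\mathcal F_x(s,\gamma'u)$ over $\mathsf U(k)$ is $d\cdot m(s)$ times a root of unity.

In (6.3), this average selects the $j$ with $jX\in N+\mathsf b$. The $\gamma'$-fixed nilpotent elements of $N+\mathsf b$ form one free orbit of $\mathsf U^{\gamma'}(k)$. Since $\gamma'$ permutes the blocks transitively, $|W_j^{\gamma'}|=|\mathsf U^{\gamma'}(k)|$. So the average is a sum of roots of unity, one for each $j\in\mathcal O^{\gamma'}$ with reduction $N$.

Such a $j$ is determined by its $d$ remaining affine coefficients. These are permuted transitively by $\gamma'$ and have a prescribed product. There are at most $d$ solutions. ∎

**Lemma 6.3.** *The function $\mathcal F^T$ is a $\mathbb Z[1/p]$-linear combination of characters of twisted representations of $\mathcal S_T\times K$.*

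*Proof.* A symmetric root of $T$ has $\alpha^\vee(s_1)=-1$. So there is at most one symmetric orbit, and it is ramified. Take trivial $\chi$-data on the other roots.

Then $\eta(j,\gamma_0)=1$ unless $\alpha(\gamma_0)=-1$, in which case it is $f_\alpha\lambda_\alpha^{-1}\chi_\alpha(-2/a_\alpha)$. This number has square $1$, because $\lambda_\alpha^2=\chi_\alpha(-1)=\chi_\alpha(a_\alpha^2)$. Hence $c_j=\langle j,\cdot\rangle\,\eta\,\theta$ is a linear character of the stabilizer of $j\in\mathcal O$.

The function $g\mapsto|W_j^g|$ is a permutation character whose values are powers of $p$. It satisfies an integral polynomial whose constant term is a power of $p$ up to sign. So its inverse is a $\mathbb Z[1/p]$-combination of characters.

Let $\ell\neq p$. An $\ell$-elementary subgroup has the form $E\times\langle\exp Y\rangle$, with $E$ of order prime to $p$. On it, (6.3) is a sum over the $E$-orbits in $\mathcal O$ of the functions
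$$\operatorname{Ind}_{E_j}^E\big(c_j\,|W_j^{(\cdot)}|^{-1}\big)\boxtimes\big(\exp(aY)\mapsto\Lambda(a\langle jX,Y\rangle)\big).$$
By Brauer's theorem, $\mathcal F^T$ has coefficients in $\mathbb Z_{(\ell)}$. This holds for every $\ell\ne p$. ∎

For $s\in\mathcal S_T$, let $m^T(s)$ be the coefficient of $\operatorname{tr}(\tau(\cdot)A_s)$ in $\mathcal F^T(s,\cdot)$. Let $i=i(s)$ be the number of cycles of the image of $s$ in $\Omega$.

**Lemma 6.4.** $m^T(s)=q^{1-i}\,m(s)$.

*Proof.* This is clear for primitive $s$, so suppose $i>1$. Let $\Theta_{\pi,s}$ be the character of $\pi=\text{c-Ind}\,\tau$ twisted by $A_s$. Put $H=H_s$. By Proposition 3.1, $m^T(s)$ and $m(s)$ are the values of
$$\mathcal A\mapsto\langle e(G')\mathrm{Tr}\mathcal A,\Theta_{\pi,s}\rangle\tag{6.4}$$
at $\mathcal A=\Theta^H[T,X,1]$ and $\mathcal A=S\Theta_{\varphi_s}$, respectively.

*Step 1.* On the elliptic set,
$$m(s)\,\Theta_{\pi,s}=\operatorname*{avg}_{t\in\bar S_\varphi}\langle j,t\rangle^{-1}\Theta_{ts}.$$
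Indeed, the characters $\langle j',\cdot\rangle$ of $S_\varphi$ separate the $G'(F)$-classes in $E(S)$. So by Lemma 5.1, both sides have the same averages over cosets of $G'(F)_{y,0+}$ in $G'(F)_y$, for every $y$.

After untwisting, both sides are combinations of depth-zero characters, because transfer preserves depth zero [W18]. On the elliptic set, such combinations are determined by these averages, by the Schneider–Stuhler formula [SS, MS].

*Step 2.* We know that $m(s)\neq0$. By Step 1 and Proposition 3.2, (6.4) is a combination of the functionals $\langle\mathcal A,S\Theta_{\varphi'}\rangle$. Here $\varphi'$ runs over parameters of $H$ that are $\hat G$-conjugate to $\varphi$. Both of our functions $\mathcal A$ have the central character of $\varphi_s$. We claim that $\varphi_s$ is the only such $\varphi'$ with this central character.

The group $\hat H$ has $n/i$ blocks $\mathrm{GL}_i$, permuted cyclically by $\hat\sigma$. So the $\hat H$-class of $\varphi'(\sigma)$ is determined by its $\hat G$-class, and we may assume $\varphi'(\sigma)=\hat\sigma$. The two Frobenius images then differ by an element of the torus $\hat S\cap\hat H\subset\hat T_s$. Thus the two characters of $T_s(F)$ agree on $T_s(F)_0$.

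Since $Z(H)$ is an induced torus over $\breve F$, we have $T_s(F)=Z(H)(F)\,T_s(F)_0$. This proves the claim. Therefore
$$m^T(s)/m(s)=\langle\Theta^H[T,X,1],S\Theta_{\varphi_s}\rangle\big/\langle S\Theta_{\varphi_s},S\Theta_{\varphi_s}\rangle .$$

*Step 3.* Since $S_{\varphi_s}\subset\hat T_s$, the character $S\Theta_{\varphi_s}$ is multiplicity free. Each constituent $\pi'$ is induced from a Deligne–Lusztig representation $\tau'$ of some $Z(H)(F)H(F)_{y,0}$. It suffices to show that $\langle\Theta^H[T,X,1],\Theta_{\pi'}\rangle=q^{1-i}$.

A topologically semisimple element of $jT(F)$ that lies in this subgroup has trivial Kottwitz invariant in $H_{\rm ad}$. It is therefore central. So only unipotent classes contribute.

Let $\mathsf H$ be the reductive quotient of $H_{\rm ad}$ at $y$. Let $a$ be its number of positive roots, and $\mathsf A$ a maximally split maximal torus. By the commutation of Fourier transform and induction, the sum $\sum_{Y\ \rm nilp}\overline{\operatorname{tr}\tau'(\exp Y)}\,\Lambda\langle N,Y\rangle$ equals $q^a$ for every regular nilpotent $N$. The inner product is therefore
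$$q^a\,|\mathsf H(k)|^{-1}\operatorname{vol}\{j:jX\in\mathfrak h_{y,0}\}.$$

There are $|\mathsf H(k)|/(q^a|\mathsf A(k)|)$ alcoves around $y$. Each carries $|\mathsf A(k)|$ coefficient vectors. Each coefficient vector gives one orbit of the pro-unipotent Iwahori subgroup, of volume $q^{-\dim\mathsf A}=q^{1-i}$. The inner product is $q^{1-i}$. ∎

### 6.3 Loop rotation

The last lemma compares different ramified tori.

**Lemma 6.5.** *For primitive $s$ and $t\in\mathcal S^0$, we have $m(st)=m(s)$.*

*Proof. Passage to equal characteristic.* By (2.2), changing $\mathfrak w$ twists everything by a character of $\mathcal S$. So we may take the Kostant section of an integral pinning.

The right side of (6.3), and $\tau$ with its $\mathcal S^0$-action, depend on $F$ only through $\Lambda$ modulo $\mathfrak p$ and the graded field $\operatorname{gr}F^{\rm tame}$ with its Galois action. We check this for each ingredient.

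- The finite groups, the set $\mathcal O$ and the spaces $W_j$ are given by linear algebra over $\operatorname{gr}\breve F$.
- For tame reciprocity maps and tame root numbers, it is Deligne's theorem [De].
- For $\nu_j$, take $b$ monomial and stabilizing the standard alcove. For $T$, the element $b_j$ is $hb\,\mathrm{Fr}(h)^{-1}$ modulo a pro-$p$ group, where the diagonal element $h$ carries the coefficients of $jX$ to those of $j_X(X)$. For $S$, $\nu_j$ is computed in the affine Weyl group.

Identities between these objects may therefore be checked for $F=k((\varpi))$. We use the coordinates of (6.2), with $S$ and the Kostant section defined over $k$.

*The symmetry.* Write $\sigma(\varpi^r)=\zeta(r)\varpi^r$ for $r\in\mathbb Z_{(p)}$, and let $\mathrm{Fr}$ fix the $\varpi^r$. Put $v(r)=\zeta(r/(q-1))$. Extend $\zeta$ and $v$ linearly to maps $X_*(S)\otimes\mathbb Z_{(p)}\to S(\bar k)$. The tame reciprocity law reads
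$$\theta(\zeta(\beta))=\big((q\Phi-1)\beta\big)(\hat\sigma)^{-1}\qquad\text{if }(q\Phi-1)\beta\in X_*(S).\tag{6.5}$$
It suffices to check this on norms from a splitting field, where it is the usual formula for $\mathbb G_m$.

Let $\vartheta$ be the automorphism of $F^{\rm tame}$ that fixes $\bar k$ and sends $\varpi^r$ to $v(r)\varpi^r$. It preserves $F$, commutes with $\sigma$, and satisfies $\vartheta^{-1}\mathrm{Fr}\,\vartheta=\sigma\mathrm{Fr}$. It therefore carries $\varphi$ to the parameter $\varphi^\vartheta$ with the same restriction to inertia and with $\varphi^\vartheta(\mathrm{Fr})=\hat\sigma\varphi(\mathrm{Fr})$.

By ellipticity, we can write $\hat\sigma=z\,c^{-1}\Phi(c)$ with $z\in Z(\hat G)$ and $c\in\hat S$. Then $c\varphi^\vartheta c^{-1}$ is the twist of $\varphi$ by the unramified character $\chi_z$ with parameter $\mathrm{Fr}\mapsto z$.

On the group side, $\vartheta(b)=v(\nu)b$. Write $\nu=\nu^\natural+\nu^0$ as the sum of its central and derived parts. Replacing $\vartheta(\varpi_1)$ by $\varpi_1$ in §2.2, and dividing $\vartheta(b)$ by $v(\nu^\natural)$, changes no $\nu_j$.

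Put $\beta=(q\Phi-1)^{-1}\nu^0$ and $h=v(\beta)$, so that $h^{-1}\mathrm{Fr}(h)=v(\nu^0)$. Then $\vartheta_1=\mathrm{Ad}(h)\circ\vartheta$ is an automorphism of $G'(F)$ that fixes $x$. Transport of structure gives, for primitive $s$,
$$\mathcal F_x(s,g)=\chi_z(g)\,\mathcal F_x(csc^{-1},\vartheta_1g).\tag{6.6}$$
Here we use that $\mathcal F_x$ does not depend on $X$, which Proposition 3.1 gives over the original field.

*The character of $(\tau,A)$ also satisfies (6.6).* The operators $\chi_z(g)\tau(\vartheta_1g)$ and $A_{csc^{-1}}$ form a second twisted representation on the same space. Both representations are induced from the stabilizer of $\tau^0_j$, which is the $\langle j,\cdot\rangle$-eigenspace of $\mathcal S^0$. This stabilizer is generated by $\mathsf G_x(k)$ and by the pairs $(s,\gamma)$ in which $\gamma\in K$ normalizes $S$ and induces the image $w$ of $s$. We allow any $w\in\Omega$ here.

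On $\mathsf G_x$, the automorphism $\vartheta_1$ fixes $S$ pointwise. So it equals $\mathrm{Ad}(y^{-1})$ for some $y\in S(k)$. Conjugate the second representation by $\tau(y)$. The two representations then agree on $\mathsf G_x(k)$.

Let $\gamma$ have image $\xi w$. Then $\vartheta_1\gamma=\delta\gamma$ with $\delta=v(\xi+(1-w)\beta)$. The element $y\,w(y)^{-1}\delta$ is central in $\mathsf G_x(k)$, and by (6.1) it acts on $\tau_j^0$ by $\omega_s(y)\theta(\delta)$. Conjugation by $\tau(y)$ multiplies $A_{csc^{-1}}$ by $\omega_s(y)^{-1}$. Also $csc^{-1}=st_0$ with $t_0=w^{-1}(c)c^{-1}$. So on $\tau_j^0$ the two actions of $(s,\gamma)$ differ by the scalar
$$\xi(z)\,\theta(\delta)\,\nu(t_0)^{-1}.$$

By (6.2), $(q\Phi-1)(\xi+(1-w)\beta)=(q-1)\Phi\xi$. Hence (6.5) gives $\theta(\delta)=(\Phi\xi)(\hat\sigma)^{-1}$. Again by (6.2),
$$\nu(t_0)=((w-1)\nu)(c)=((\Phi-1)\xi)(c)=(\Phi\xi)\big(c\,\Phi(c)^{-1}\big)=\xi(z)\,(\Phi\xi)(\hat\sigma)^{-1}.$$
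The scalar is $1$, so the two representations are isomorphic.

*Conclusion.* Comparing with (6.6) gives $m(st_0)=m(s)$ for all $s$ above a generator $w$. Since $m$ is a class function, it is also invariant on this coset under $(w^{-1}-1)\mathcal S^0$ and under $Z(\hat G)$.

These elements generate $\mathcal S^0$. Indeed, write $t\in\hat S_{\rm ad}^\Phi$ as $(w^{-1}-1)c_1$. Then $(\Phi-1)c_1\in\hat S_{\rm ad}^w=\langle\hat\sigma\rangle$, so $c_1\in c^{\mathbb Z}\hat S_{\rm ad}^\Phi$. ∎

### 6.4 End of the proof

By Lemma 6.5 and the non-primitive case, $m$ is a function on $\Omega$. Let $R(\Omega)$ be the character ring of $\Omega$. By Lemmas 6.3 and 6.4, $q^{1-i}m\in R(\Omega)[1/p]$. The function $q^{i}$ is the permutation character of $\Omega$ on $k^n$, so $m\in R(\Omega)[1/p]$.

By Lemma 6.2 and the non-primitive case, $d\cdot m$ takes algebraic integer values and $|m|\le1$. Since $p\nmid nd$, it follows that $m\in R(\Omega)$. A virtual character with $|m|\le1$ and $m(1)=1$ is a linear character.

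This proves Theorem D, and hence Theorem A. ∎

## 7. Proofs of the corollaries

*Corollary B.* For $s\in S_{\underline\varphi}$, Proposition 3.1 and (2.4) give $\underline\Theta_s\circ f=\Theta_{\hat f(s)}$. By Theorem A,
$$\sum_{\underline\rho}\operatorname{tr}\underline\rho(s)\,\Theta_{\pi_{\underline\varphi,\underline\rho}}\circ f=\sum_\rho\operatorname{tr}\rho(\hat f(s))\,\Theta_{\pi_{\varphi,\rho}}.$$
Compare the coefficients of $\operatorname{tr}\underline\rho$. The pull-back is semisimple of finite length, so its character determines it. ∎

*Corollary C.* Let $c_{\mathfrak w}$ be the coefficient, in the local character expansion at $1$, of the regular nilpotent orbit attached to $\mathfrak w$. By Shelstad's formula [Sh], in the form used in [K19, §6.2], $c_{\mathfrak w}(\hat\mu_{jX})$ is $1$ if $j$ is conjugate to $j_X$, and $0$ otherwise.

Hence $c_{\mathfrak w}(\Theta_s)=1$ for every $s$. By Theorem A, $c_{\mathfrak w}(\pi_{\varphi,\rho})$ is $1$ for trivial $\rho$ and $0$ otherwise. By [MW], this coefficient is nonzero exactly for $\mathfrak w$-generic representations. ∎
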